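# Convergence of high order discontinuous Galerkin schemes for systems of hyperbolic conservation laws with shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that semidiscrete discontinuous Galerkin schemes of arbitrary polynomial degree converge, along subsequences, to entropy solutions of one dimensional $2\times2$ systems of conservation laws after shocks have formed. For genuinely nonlinear systems we treat the standard scheme, with no limiter and no artificial viscosity. The result holds under a condition on the range of the numerical solution that can be checked a posteriori. For isentropic gas dynamics we add a cellwise damping driven by the a posteriori residual. Convergence is then unconditional, for all bounded data including vacuum, and the order of accuracy $p+1/2$ for smooth solutions is retained.

## 1. Introduction

Discontinuous Galerkin (dG) schemes are among the most widely used high order methods for hyperbolic systems. Their error analysis for nonlinear systems is largely confined to smooth solutions, although the solutions of interest usually contain shocks.

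Giesselmann, Makridakis and Pryer [GMP15] derived a posteriori estimates for these schemes by combining reconstructions with relative entropy. They point out that their estimator does not converge once the solution is discontinuous. Later estimates that allow shocks concern scalar equations [GK23] or assume small total variation of the numerical solution [BCS21, GS23, BG24]. A more basic question has remained open: does a high order dG scheme for a system converge at all past the first shock?

For scalar equations the standard scheme satisfies a cell entropy inequality for the square entropy [JS94]. The published convergence proofs add shock capturing terms [JJS95, CG96]. Recently, Wei and Shu [WS26] proved convergence of a damped dG scheme for convex scalar laws, assuming a uniform $L^\infty$ bound. For systems, dG schemes with shock capturing are known to converge to measure valued solutions [HM14, ZM16]. Strong convergence for $2\times2$ systems has been obtained by compensated compactness for first order schemes [DiP83a, DCL85, Che86] and for some second order schemes [CL93, CL97]. We know of no such result for a dG scheme of positive degree, or for any scheme of order higher than two for gas dynamics.

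We prove two convergence theorems. Both hold for every degree $p\ge1$ and on arbitrary meshes.

- **Theorem 5.5** covers the unmodified scheme of [GMP15]. Suppose that locally the numerical solution stays in a small ball, independent of the mesh, around a state at which no characteristic speed vanishes. Then, for systems of any size, the flux residual is $O(h^{1/2})$ in $L^2$ and every strong limit is an entropy solution. For genuinely nonlinear $2\times2$ systems a subsequence does converge strongly. No bound on the total variation is assumed.
- **Theorem 6.3** covers isentropic gas dynamics with any adiabatic exponent and any bounded data, including vacuum. A damping term built from the same residual gives convergence with no assumption on the numerical solution. Proposition 6.4 shows that the scheme remains high order.

The first theorem faces two obstacles. The standard scheme dissipates only at cell interfaces, so it does not obviously control oscillations inside a cell. Also, for a nonquadratic entropy it has no cell entropy inequality, which is why modified schemes such as [CS17] were introduced. Lemma 5.2 overcomes both. An oscillation inside a cell is transported to the cell boundary and must create a jump there, and we quantify this with an explicit corrector.

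Correctors of this kind are familiar from hypocoercivity [Vil09]. Ours is homogeneous under dilations and replaces the Gagliardo–Nirenberg inequalities used for hyperviscosity in [Tad04]. Nonlinear stability of difference schemes for small oscillations goes back to [MO78]. The form of the damping in the second theorem is taken from [LLS21, WS26] and is related to [Abg18]. The invariance argument for the cell means follows [ZS10, GP16].

The results have limits. We do not prove uniqueness of the limit or an error bound past shocks, except for the case discussed in Remark 5.6. The range condition in Theorem 5.5 is assumed, not derived from the data. As in [GMP15], time is not discretised.

In §2 we collect the facts we need on conservation laws and compensated compactness. In §3 we define the schemes, and in §4 we derive their entropy balance from a flux reconstruction. We treat the standard scheme in §5 and gas dynamics in §6.

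## 2. Preliminaries, conservation laws and compensated compactness

Let $U\subset\mathbb R^d$ be open and convex, and let $f:U\to\mathbb R^d$ be smooth. On the circle $S^1$ of unit length we consider
$$\partial_t u+\partial_x f(u)=0\quad\text{in }S^1\times(0,T),\qquad u(\cdot,0)=u_0. \tag{2.1}$$
An *entropy pair* is a pair of smooth functions $(\eta,q)$ with $Dq=D\eta\,Df$. We assume there is one, $(\eta_*,q_*)$, with $D^2\eta_*$ positive definite. We write
$$\langle u,\eta,\varphi\rangle:=\int_0^T\!\!\int_{S^1}\eta(u)\,\partial_t\varphi+q(u)\,\partial_x\varphi\,dx\,dt+\int_{S^1}\eta(u_0)\,\varphi(\cdot,0)\,dx .$$

**Definition 2.1 (entropy solution).** A bounded function $u$ is an entropy solution of (2.1) if, for all $0\le\varphi\in C_c^\infty(S^1\times[0,T))$, we have $\langle u,\eta,\varphi\rangle=0$ for the affine entropies and $\langle u,\eta_*,\varphi\rangle\ge0$.

**Lemma 2.2 (Murat [Mur81]).** Suppose a sequence is bounded in $W^{-1,\infty}_{loc}$ and is the sum of a sequence precompact in $H^{-1}_{loc}$ and a sequence bounded in $L^1_{loc}$. Then it is precompact in $H^{-1}_{loc}$.

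**Theorem 2.3 (DiPerna [DiP83a]).** Let $d=2$ and let (2.1) be strictly hyperbolic and genuinely nonlinear near $u_*$. There is a closed ball around $u_*$ with the following property. If functions $u_n$ take values in this ball, and $\partial_t\eta(u_n)+\partial_xq(u_n)$ is precompact in $H^{-1}_{loc}$ for every entropy pair defined near the ball, then a subsequence converges almost everywhere.

Isentropic gas dynamics with exponent $\gamma>1$ is the system
$$u=(\rho,m),\qquad f(u)=\Big(m,\ \frac{m^2}{\rho}+\frac{\vartheta^2}{\gamma}\rho^\gamma\Big),\qquad \vartheta=\frac{\gamma-1}{2}. \tag{2.2}$$
Put $v=m/\rho$. For $M>0$ the set
$$\mathfrak O:=\{(\rho,m):\ \rho\ge0,\ |m|\le\rho\,(M-\rho^\vartheta)\}$$
is compact and convex, and $f$ is Lipschitz on it. Any datum with bounded density and velocity takes values in $\mathfrak O$ for some $M$.

For $\psi\in C^\infty(\mathbb R)$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}$, the *weak entropy pairs* are
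$$(\eta^\psi,q^\psi):=\rho\int_{-1}^1\big(1,\ v+\vartheta s\rho^\vartheta\big)\,\psi(v+s\rho^\vartheta)\,(1-s^2)^\lambda\,ds .$$
They are continuous on $\mathfrak O$. For this system $\eta_*$ denotes the entropy with $\psi(s)=s^2/2$, which is a multiple of the mechanical energy.

Each $\eta^\psi$ is $\rho$ times a smooth function of $(v,\rho^\vartheta)$, and the operators $\rho\partial_\rho$ and $\rho\partial_m$ preserve smooth functions of $(v,\rho^\vartheta)$. Moreover, the quadratic form $D^2\eta_*$ at $(\xi_1,\xi_2)$ is comparable to $\rho^{\gamma-2}\xi_1^2+\rho^{-1}(\xi_2-v\xi_1)^2$. Hence, in the interior of $\mathfrak O$,
$$|D^k\eta^\psi|\le C_{\psi,k}\,\rho^{1-k},\qquad D^2\eta_*\ge c\,\rho^{\beta-2}\,\mathrm{Id},\qquad \beta:=\max(2,\gamma). \tag{2.3}$$

**Theorem 2.4 (classical facts on gas dynamics).** Let $\alpha_0:=\sup_{\mathfrak O}(|v|+\vartheta\rho^\vartheta)$.

1. If $\psi$ is convex on $[-M,M]$, then $\eta^\psi$ is convex on $\mathfrak O$ [LPT94].
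2. The Riemann solution with data in $\mathfrak O$ takes values in $\mathfrak O$, has wave speeds in $[-\alpha_0,\alpha_0]$, and satisfies the entropy inequality for every convex weak entropy [DCL85, CLF00, Daf16].
3. If functions $u_n$ take values in $\mathfrak O$, and $\partial_t\eta^\psi(u_n)+\partial_xq^\psi(u_n)$ is precompact in $H^{-1}_{loc}$ for every $\psi$, then a subsequence converges almost everywhere [DiP83b, DCL85, Che86, LPT94, LPS96].

## 3. The semi-discrete scheme

Partition $S^1$ into cells $I_j=(x_j,x_{j+1})$ of length $h_j$, and let $h=\max_jh_j$. Fix $p\ge1$. Let $\mathbb P^p$ denote the polynomials of degree at most $p$, and $\mathbb V_p$ the $\mathbb R^d$-valued piecewise polynomials of that degree.

Write $u_j^\pm=u_h(x_j^\pm)$, and let $\bar u_j$ be the mean of $u_h$ on $I_j$. The numerical flux $F$ is locally Lipschitz with $F(a,a)=f(a)$, and $F_j:=F(u_j^-,u_j^+)$.

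We seek $u_h(t)\in\mathbb V_p$, absolutely continuous in $t$, such that for all $j$ and all $\phi\in(\mathbb P^p)^d$
$$\int_{I_j}\big(\partial_tu_h+\kappa_j(u_h-\bar u_j)\big)\cdot\phi-f(u_h)\cdot\partial_x\phi\,dx+F_{j+1}\cdot\phi(x_{j+1})-F_j\cdot\phi(x_j)=0. \tag{3.1}$$
Here $\kappa_j(t)\ge0$ is locally integrable. The standard dG scheme is the case $\kappa_j\equiv0$. Throughout, we consider sequences of meshes with $h\to0$ and assume $u_h(\cdot,0)\to u_0$ in $L^1(S^1)$.

Let $\|\cdot\|_j$ be the supremum norm on $I_j$, and set
$$o_j:=\|u_h-\bar u_j\|_j,\qquad J_j:=|u_j^+-u_j^-|+|u_{j+1}^+-u_{j+1}^-| .$$
Equivalence of norms on $\mathbb P^p$ gives
$$h_j^k\|\partial_x^ku_h\|_j\le Co_j\quad(k\ge1),\qquad \int_{I_j}|u_h-\bar u_j|^2dx\ge c\,h_jo_j^2. \tag{3.2}$$
Unless stated otherwise, the constants $c,C>0$ do not depend on the mesh. We identify a family of cell quantities, such as $(o_j)$, with the corresponding piecewise constant function.

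## 4. Reconstruction and entropy balance

We use the flux reconstruction of [GMP15], written for a general numerical flux as in [DG16].

**Definition 4.1 (reconstruction of $f(u_h)$).** Let $\widehat f\in\mathbb V_{p+1}$ be the continuous function with $\widehat f(x_j)=F_j$ for which the *flux residual*
$$r:=\widehat f-f(u_h)$$
is orthogonal to $\mathbb P^{p-1}$ on every cell.

These conditions determine $\widehat f$. Indeed, a polynomial in $\mathbb P^{p+1}$ with vanishing end values equals $(x-x_j)(x_{j+1}-x)\pi$ for some $\pi\in\mathbb P^{p-1}$, and testing with $\pi$ shows that it is zero if its moments vanish.

**Lemma 4.2 (properties of the reconstruction).** The scheme (3.1) is equivalent to
$$\partial_tu_h+\partial_x\widehat f+\kappa_j(u_h-\bar u_j)=0\quad\text{on each }I_j. \tag{4.1}$$
For every $\pi\in(\mathbb P^p)^d$,
$$\|\widehat f-\pi\|_j+\|r\|_j\le C\big(\|f(u_h)-\pi\|_j+J_j\big), \tag{4.2}$$
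where $C$ depends only on $p$, $d$ and the Lipschitz constant of $F$ on the range of $u_h$.

*Proof.* Since $\partial_x\phi\in\mathbb P^{p-1}$, we may replace $f(u_h)$ by $\widehat f$ in (3.1). Integrating by parts gives (4.1), because its left side is a polynomial of degree at most $p$.

The polynomial $\widehat f-\pi$ has the same moments against $\mathbb P^{p-1}$ as $f(u_h)-\pi$, and their end values differ by at most $CJ_j$. Equivalence of norms on $\mathbb P^{p+1}$ gives (4.2). ∎

For an entropy pair $(\eta,q)$ define
$$Q_j^\pm:=q(u_j^\pm)+D\eta(u_j^\pm)\big(F_j-f(u_j^\pm)\big),\qquad Q_j:=\tfrac12(Q_j^-+Q_j^+),\qquad \mathcal D_j^\eta:=Q_j^--Q_j^+,$$
$$V_j^\eta:=\int_{I_j}\partial_x\big(D\eta(u_h)\big)\,r\,dx,\qquad B_j^\eta:=\int_{I_j}\big(D\eta(u_h)-D\eta(\bar u_j)\big)(u_h-\bar u_j)\,dx .$$
The quantity $\mathcal D_j^\eta=\mathcal D^\eta(u_j^-,u_j^+)$ is the interface dissipation of [Tad87]. Differentiating $q+D\eta\,(F-f)$ along $w_s=a+s(b-a)$, with $F=F(a,b)$ held fixed, gives
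$$\mathcal D^\eta(a,b)=\int_0^1(b-a)^{\mathsf T}D^2\eta(w_s)\big(f(w_s)-F(a,b)\big)\,ds. \tag{4.3}$$

**Lemma 4.3 (entropy balance).** For every entropy pair,
$$\frac{d}{dt}\int_{I_j}\eta(u_h)\,dx+Q_{j+1}-Q_j=\Pi_j^\eta:=V_j^\eta-\tfrac12\big(\mathcal D_j^\eta+\mathcal D_{j+1}^\eta\big)-\kappa_jB_j^\eta. \tag{4.4}$$
If $\eta$ is affine, then $\Pi_j^\eta=0$.

*Proof.* Multiplying (4.1) by $D\eta(u_h)$ gives
$$\partial_t\eta(u_h)+\partial_x\big(q(u_h)+D\eta(u_h)r\big)=\partial_x\big(D\eta(u_h)\big)r-\kappa_jD\eta(u_h)(u_h-\bar u_j).$$
Integrate over $I_j$, and use $Q_{j+1}^-=Q_{j+1}+\frac12\mathcal D^\eta_{j+1}$ and $Q_j^+=Q_j-\frac12\mathcal D^\eta_j$. For affine $\eta$, each of $V_j^\eta$, $\mathcal D_j^\eta$ and $B_j^\eta$ vanishes. ∎

Let $\eta_h$ be the piecewise constant function of the cell means of $\eta(u_h)$. Let $Q_h$ be the continuous piecewise linear interpolant of the $Q_j$, and put $\Pi_h^\eta:=\Pi_j^\eta/h_j$ on $I_j$. Then (4.4) reads $\partial_t\eta_h+\partial_xQ_h=\Pi_h^\eta$. Hence for test functions $\varphi$,
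$$-\iint\Pi_h^\eta\,\varphi=\iint\eta_h\,\partial_t\varphi+Q_h\,\partial_x\varphi+\int\eta_h(\cdot,0)\,\varphi(\cdot,0). \tag{4.5}$$

**Lemma 4.4 (compactness and consistency).** Let $\mathcal R\subset S^1\times[0,T)$ be relatively open. Suppose that on $\mathcal R$ the functions $u_h$ take values in a compact set on which $F$ is Lipschitz, $\eta$ and $q$ are continuous, and $D\eta$ is bounded. Suppose also that $o_j+J_j\to0$ in $L^1_{loc}(\mathcal R)$.

1. If $\Pi_h^\eta$ is bounded in $L^1_{loc}(\mathcal R)$, then $\partial_t\eta(u_h)+\partial_xq(u_h)$ is precompact in $H^{-1}_{loc}$ of the interior of $\mathcal R$.
2. If $u_h\to u$ almost everywhere in $\mathcal R$, then $\langle u,\eta,\varphi\rangle=-\lim\iint\Pi_h^\eta\varphi$ for all $\varphi\in C_c^\infty(\mathcal R)$.

*Proof.* We have $|Q_j^\pm-q(u_j^\pm)|\le C|u_j^+-u_j^-|$. By uniform continuity, the bounded functions $\eta(u_h)-\eta_h$ and $q(u_h)-Q_h$ therefore tend to zero locally in measure, and hence in $L^2_{loc}$. Since
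$$\partial_t\eta(u_h)+\partial_xq(u_h)=\partial_t\big(\eta(u_h)-\eta_h\big)+\partial_x\big(q(u_h)-Q_h\big)+\Pi_h^\eta,$$
the first claim follows from Lemma 2.2. The second follows from (4.5), because $\eta_h(\cdot,0)\to\eta(u_0)$ locally in $L^1$. ∎

## 5. Convergence of the standard scheme

In this section the $\kappa_j\ge0$ are arbitrary. The case of main interest is $\kappa_j\equiv0$.

**Definition 5.1 (admissible state).** A state $u_*\in U$ is *admissible* if $A:=Df(u_*)$ is invertible and
$$\mathcal D^{\eta_*}(a,b)\ge c|a-b|^2\quad\text{for all }a,b\text{ near }u_*. \tag{5.1}$$

Suppose that $F(a,b)=\frac12(f(a)+f(b))-\frac12S(b-a)+o(|b-a|)$ as $a,b\to u_*$, for some matrix $S$. By (4.3), condition (5.1) holds if $D^2\eta_*(u_*)S$ is positive definite. This covers the local and global Lax–Friedrichs fluxes, where $S$ is a positive multiple of the identity. It also covers the Roe and Godunov fluxes, where $S=|A|$, since $A$ is invertible and self-adjoint with respect to $D^2\eta_*(u_*)$. With these fluxes every state of the $p$-system is admissible.

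Fix an admissible state $u_*$ and a small $\delta\in(0,1]$. In the next two lemmas we assume that
$$|u_h-u_*|\le\delta\quad\text{on }I_{j-1}\cup I_j\cup I_{j+1}, \tag{5.2}$$
and constants do not depend on $\delta$. Let $y_j$ be the midpoint of $I_j$, and set
$$z_0:=\frac{u_h(y_j)-u_*}{\delta},\qquad z_k:=\frac{h_j^k\,\partial_x^ku_h(y_j)}{\delta}\quad(1\le k\le p+1),$$
$$N:=\max_{1\le k\le p}|z_k|^{1/k},\qquad \omega_j:=\delta^2N^{2p+2}.$$
Then $|z_0|\le1$, $z_{p+1}=0$ and $N\le C$. By Taylor expansion and (3.2),
$$h_j^k\|\partial_x^ku_h\|_j\le C\delta N^k\quad(k\ge1),\qquad c\,\delta N^p\le o_j\le C\delta N. \tag{5.3}$$

Let $g$ be a smooth function of $u$. In the chain rule for $\partial_x^kg(u_h)$, every term other than $Dg(u_h)\partial_x^ku_h$ contains at least two derivatives of $u_h$ as factors. Thus
$$h_j^k\partial_x^kg(u_h)=Dg(u_h)\,h_j^k\partial_x^ku_h+O(\delta^2N^k),\qquad1\le k\le p+1. \tag{5.4}$$
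For $k=p+1$ the first term on the right vanishes. So the Taylor polynomial $\mathcal Tg\in\mathbb P^p$ of $g(u_h)$ at $y_j$ satisfies
$$\|g(u_h)-\mathcal Tg\|_j+h_j\|\partial_x(g(u_h)-\mathcal Tg)\|_j\le C_g\,\delta^2N^{p+1}. \tag{5.5}$$
By (4.2),
$$\|\widehat f-\mathcal Tf\|_j+\|r\|_j\le C(\delta^2N^{p+1}+J_j). \tag{5.6}$$
Since $r$ is orthogonal to $\mathbb P^{p-1}$, we may subtract $\mathcal TD\eta$ from $D\eta(u_h)$ in $V_j^\eta$. For every entropy $\eta$ this gives
$$|V_j^\eta|\le C_\eta\,\delta^2N^{p+1}(\delta^2N^{p+1}+J_j)\le C_\eta\,\delta\,(\omega_j+J_j^2). \tag{5.7}$$

It remains to control $\omega_j$, which the interface dissipation does not see directly.

**Lemma 5.2 (jumps control the interior of a cell).** If $\delta$ is small enough, there is a $C^1$ function $\Lambda_j$ of $u_h|_{I_j}$ such that, under (5.2),
$$|\Lambda_j|\le Co_j^2,\qquad h_j\frac{d\Lambda_j}{dt}\le-\omega_j+C\big(J_j^2+\kappa_jh_jo_j^2\big). \tag{5.8}$$

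*Proof.* We first take $\kappa_j=0$. Differentiate (4.1) $k$ times and evaluate at $y_j$. By (5.6) and an inverse inequality, replacing $\widehat f$ by $\mathcal Tf$ changes $h_j^{k+1}\partial_x^{k+1}\widehat f$ by at most $C(\delta^2N^{p+1}+J_j)$. Using (5.4) and $Df(u_h)=A+O(\delta)$, we obtain
$$h_j\dot z_k=-Az_{k+1}+g_k,\qquad|g_k|\le C\big(\delta N^{k+1}+J_j/\delta\big),\qquad0\le k\le p. \tag{5.9}$$

For $1\le k\le p$ put
$$n_k:=\frac{2p+2}{k}>2,\qquad X_k:=|z_k|^{n_k},\qquad L_k:=|z_k|^{n_k-2}\,z_{k-1}\cdot Az_k,$$
and set $X_{p+1}:=0$. Then $\max_kX_k=N^{2p+2}$.

The map $z\mapsto|z|^{n_k-2}Az$ is $C^1$, with derivative bounded by $C|z|^{n_k-2}$. Also
$$|z_k|^{n_k-1}\le N^{2p+2-k},\qquad|z_{k-1}||z_k|^{n_k-2}\le N^{2p+1-k},$$
and both bounds are at most $CN^{p+1}$. Since $A$ is invertible, (5.9) yields
$$h_j\dot L_k\le-2c_0X_k+C|z_{k-1}||z_k|^{n_k-2}|z_{k+1}|+C\mathcal E,\qquad\mathcal E:=\delta N^{2p+2}+N^{p+1}J_j/\delta .$$
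By Young's inequality the middle term is at most $c_0X_k+C(|z_{k-1}||z_{k+1}|)^{n_k/2}$. With $\theta_k:=\frac{k-1}{2k}$ this gives
$$h_j\dot L_k\le-c_0X_k+CX_{k-1}^{\theta_k}X_{k+1}^{1-\theta_k}+C\mathcal E. \tag{5.10}$$
For $k=1$ we have used $|z_0|\le1$, and the factor $X_0^{\theta_1}$ is read as $1$.

Let $\Gamma\ge1$ and $\Sigma:=\sum_{k=1}^p\Gamma^kX_k$. Since $\theta_k(k-1)+(1-\theta_k)(k+1)=k+1/k$, we have
$$\Gamma^kX_{k-1}^{\theta_k}X_{k+1}^{1-\theta_k}=\Gamma^{-1/k}\big(\Gamma^{k-1}X_{k-1}\big)^{\theta_k}\big(\Gamma^{k+1}X_{k+1}\big)^{1-\theta_k}\le\Gamma^{-1/p}\,\Sigma .$$
Multiply (5.10) by $\Gamma^k$, sum over $k$, and fix $\Gamma$ so large that the cross terms total at most $c_0\Sigma/2$. For small $\delta$, Young's inequality applied to $\mathcal E$ then gives
$$h_j\frac{d}{dt}\sum_{k=1}^p\Gamma^kL_k\le-\frac{c_0}{2}N^{2p+2}+C\mathcal E\le-\frac{c_0}{4}N^{2p+2}+C\frac{J_j^2}{\delta^2}.$$
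So $\Lambda_j:=4c_0^{-1}\delta^2\sum_k\Gamma^kL_k$ satisfies the differential inequality in (5.8). By (5.3),
$$\delta^2|L_k|\le C\delta^2N^{2p+1}\le Co_j^2,$$
which is the bound on $|\Lambda_j|$.

If $\kappa_j\neq0$, then (5.9) has the extra term $-\kappa_jh_jz_k$ for $k\ge1$, and an extra term of size at most $\kappa_jh_jo_j/\delta$ for $k=0$. These change $\delta^2h_j\dot L_k$ by at most
$$C\kappa_jh_j\big(\delta^2|L_k|+\delta o_j|z_1|^{2p+1}\big)\le C\kappa_jh_jo_j^2. \qquad∎$$

**Lemma 5.3 (cell entropy inequality for systems).** Let $E_j:=\omega_j+J_j^2+\kappa_jh_jo_j^2$. There are $\delta(u_*)>0$ and $\nu>0$ such that, under (5.2) with $\delta=\delta(u_*)$,
$$\Pi_j^{\eta_*}+\nu h_j\frac{d\Lambda_j}{dt}\le-cE_j. \tag{5.11}$$
Moreover $\|r\|_j^2\le CE_j$, and $|\Pi_j^\eta|\le C_\eta E_j$ for every entropy $\eta$.

*Proof.* By (5.7), (5.1) and (3.2),
$$\Pi_j^{\eta_*}\le C_1\delta(\omega_j+J_j^2)-c_1\big(J_j^2+\kappa_jh_jo_j^2\big).$$
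Add $\nu$ times (5.8), with $\nu$ so small that its last term uses at most half of $c_1$. Then choose $\delta$ so small that $C_1\delta\le\frac12\min(\nu,c_1/2)$. This proves (5.11).

The remaining bounds follow from (5.6), (5.7), the estimate $|\mathcal D^\eta(a,b)|\le C_\eta|a-b|^2$ given by (4.3), and $|B_j^\eta|\le C_\eta h_jo_j^2$. ∎

When Theorem 2.3 applies at $u_*$, we take $\delta(u_*)$ smaller than the radius given there.

**Assumption 5.4 (range condition).** The set $S^1\times[0,T)$ is covered by finitely many relatively open sets $\mathcal R$, independent of $h$. For each of them there is an admissible state $u_*$ such that $|u_h-u_*|\le\delta(u_*)$ on $\mathcal R$.

Like the range condition in [GMP15], this involves only the computed solution. It allows large data, arbitrarily many shocks and unbounded total variation. It requires the individual shocks to be weak.

**Theorem 5.5 (convergence of the standard scheme).** Let $p\ge1$, and let $u_h$ solve (3.1) with any $\kappa_j\ge0$, for example $\kappa_j\equiv0$. Under Assumption 5.4 the following hold.

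1. For every $T'<T$, $\ \|\widehat f-f(u_h)\|_{L^2(S^1\times(0,T'))}\le Ch^{1/2}$.
2. Every almost everywhere limit of a subsequence of $u_h$ is an entropy solution of (2.1).
3. If $d=2$ and the system is strictly hyperbolic and genuinely nonlinear near the states $u_*$, then a subsequence of $u_h$ converges almost everywhere to an entropy solution.
4. For any $d$, the same is true if the total variation of the cell means is bounded uniformly in $t$ and $h$.

*Proof.* Fix one of the sets $\mathcal R$ and $0\le\varphi\in C_c^\infty(\mathcal R)$. For small $h$, condition (5.2) holds for all cells and times that meet the support of $\varphi$. Divide (5.11) by $h_j$, multiply by $\varphi$ and integrate. This gives
$$c\iint\frac{E_j}{h_j}\,\varphi\le-\iint\Pi_h^{\eta_*}\varphi+\nu\iint\Lambda_j\,\partial_t\varphi+\nu\int\Lambda_j(0)\,\varphi(\cdot,0). \tag{5.12}$$
The right side is bounded independently of $h$, by (4.5) and (5.8). Thus $E_j/h_j$ is bounded in $L^1_{loc}(\mathcal R)$, and $E_j=O(h)$ in $L^1_{loc}(\mathcal R)$.

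The first claim follows from $\|r\|_j^2\le CE_j$. By (5.3) we have $o_j^{2p+2}\le C\omega_j$, so $o_j+J_j\to0$ in $L^1_{loc}(\mathcal R)$. Hence Lemma 4.4 applies on $\mathcal R$.

The two terms containing $\Lambda_j$ in (5.12) tend to zero, because $|\Lambda_j|\le Co_j^2$. For the initial term we use (3.2) and the convergence of $u_h(\cdot,0)$, which together imply $o_j(0)\to0$ in $L^2$. So if $u_h\to u$ almost everywhere, (5.12) and Lemma 4.4 give $\langle u,\eta_*,\varphi\rangle\ge0$. They also give $\langle u,\eta,\varphi\rangle=0$ for affine $\eta$. A partition of unity proves the second claim.

For every entropy $\eta$, Lemma 5.3 shows that $\Pi_h^\eta$ is bounded in $L^1_{loc}(\mathcal R)$. Lemma 4.4 and Theorem 2.3 then give a subsequence converging almost everywhere on $\mathcal R$. There are finitely many sets $\mathcal R$, so the third claim follows.

Finally, by (4.5) with affine $\eta$, the time derivative of the cell means is bounded in $L^\infty(0,T;W^{-1,\infty})$. With a bound on their total variation, the Aubin–Lions lemma shows that they are precompact in $L^1$. Since $o_j\to0$, so is $u_h$. ∎

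**Remark 5.6 (identification of the limit).** The proof is local and applies on the real line as well. Suppose there that the system is strictly hyperbolic, with genuinely nonlinear or linearly degenerate fields. Suppose also that $u_0-u_*\in L^1$ and that the total variation in the fourth claim is small. Then [BG24] identifies every limit with the semigroup solution, so the whole sequence converges. This includes the full Euler equations near a state with nonzero characteristic speeds.

**Remark 5.7 (sonic states).** Lemma 5.2 fails if $A$ is singular. Take $f(u)=u^2/2$, $p=2$ and $\kappa_j=0$. On every cell let $u_h=\varepsilon(\frac52\xi^2-\frac32)$, where $\xi\in(-1,1)$ is the local coordinate. All traces equal $\varepsilon$, and $f(u_h)$ is even with mean $\varepsilon^2/2$. Hence $\widehat f$ is constant, and $u_h$ is a steady state with $J_j=0$ but $r\ne0$.

So jumps alone cannot control the residual near a sonic state, however small $\varepsilon$ is. See [Ren15] for steady dG solutions containing a shock.

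## 6. Unconditional convergence for gas dynamics

We now consider (2.2) with data $u_0$ taking values in $\mathfrak O$. Strong shocks, sonic points and vacuum are all allowed. We use the Lax–Friedrichs flux
$$F(a,b)=\tfrac12\big(f(a)+f(b)\big)-\tfrac\alpha2(b-a),\qquad\alpha>\alpha_0\text{ fixed}.$$
The damping is determined by the residual of Definition 4.1:
$$\kappa_j:=K\,\frac{\|r\|_j+o_j^{p+1}}{h_j\,\sigma_j^{\beta}},\qquad\sigma_j:=\inf_{x\in I_j}\operatorname{dist}\big(u_h(x),\partial\mathfrak O\big). \tag{6.1}$$
Here $K>0$ is a parameter, which may depend on $h$.

We assume that $u_h(\cdot,0)$ takes values in a compact subset of the interior of $\mathfrak O$, which may depend on $h$. Such approximations always exist. For example, take the cell means of $(1-h)u_0+hu^\circ$, where $u^\circ$ is a fixed interior point.

For $a,b\in\mathfrak O$ define
$$w(a,b):=\frac{a+b}2-\frac{f(b)-f(a)}{2\alpha}.$$
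This is the mean of the Riemann solution over $|x|<\alpha t$. By Theorem 2.4 and Jensen's inequality, $w=w(a,b)$ lies in $\mathfrak O$, and every convex weak entropy satisfies
$$2\alpha\,\eta(w)\le\alpha\big(\eta(a)+\eta(b)\big)+q(a)-q(b). \tag{6.2}$$
Also
$$F(a,b)=f(a)-\alpha(w-a)=f(b)+\alpha(w-b). \tag{6.3}$$

**Lemma 6.1 (existence and invariance).** The scheme (3.1), (6.1) has a unique solution for all $t\ge0$, and this solution takes values in the interior of $\mathfrak O$.

*Proof.* The scheme is an ordinary differential equation whose right side is locally Lipschitz as long as all $\sigma_j>0$. It suffices to bound the $\sigma_j$ from below on a finite interval of existence. In this proof constants may depend on the mesh.

Let $\ell$ range over the affine functions with $|\nabla\ell|=1$ that are nonnegative on $\mathfrak O$. On $\mathfrak O$ we have $\operatorname{dist}(\cdot,\partial\mathfrak O)=\inf_\ell\ell$.

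Put $a=u_j^+$, $b=u_{j+1}^-$ and $w_j=w(u_j^-,u_j^+)$. By (6.3),
$$h_j\frac{d\bar u_j}{dt}=F_j-F_{j+1}=\alpha\big(2w(a,b)+w_j+w_{j+1}-2a-2b\big).$$
The end values of the nonnegative polynomial $\ell(u_h)$ are bounded by a multiple of its mean. Hence
$$h_j\frac{d}{dt}\ell(\bar u_j)\ge-2\alpha\big(\ell(a)+\ell(b)\big)\ge-C\ell(\bar u_j).$$
So there is $\varepsilon>0$ such that $\ell(\bar u_j)\ge2\varepsilon$ on the whole interval, for all $j$ and $\ell$.

Fix $x\in I_j$ and let $y(t)=\ell(u_h(x,t))$. Whenever $y\le\varepsilon$, we have $o_j\ge\varepsilon$ and $\sigma_j\le y$. Then (4.1) gives
$$\dot y\ge-C+\kappa_j\big(\ell(\bar u_j)-y\big)\ge-C+\frac{K\varepsilon^{p+2}}{h_j\,y^\beta}.$$
This is positive when $y$ is below a threshold that does not depend on $x$ or $\ell$. So $\sigma_j$ is bounded from below. ∎

**Lemma 6.2 (control of all weak entropies).** Put
$$G_j:=\tfrac12\big(\mathcal D_j^{\eta_*}+\mathcal D_{j+1}^{\eta_*}\big)+\kappa_jB_j^{\eta_*}.$$
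Then $G_j\ge c\,(J_j^\beta+Ko_j^{p+3})$. For every $\psi$, with minimum and maximum taken over $[-M,M]$,
$$-\Big(\max\psi''+\frac{C_\psi}K\Big)G_j\le\Pi_j^{\eta^\psi}\le-\Big(\min\psi''-\frac{C_\psi}K\Big)G_j. \tag{6.4}$$
The constants $c$ and $C_\psi$ do not depend on $K$.

*Proof.* Let $\eta$ be a convex weak entropy. By (6.3), convexity and (6.2),
$$\begin{aligned}\mathcal D^\eta(a,b)&=q(a)-q(b)-\alpha D\eta(a)(w-a)-\alpha D\eta(b)(w-b)\\&\ge q(a)-q(b)+\alpha\big(\eta(a)+\eta(b)-2\eta(w)\big)\ge0.\end{aligned}$$
The same argument applies with $\alpha_0$ in place of $\alpha$, and $\mathcal D^\eta$ is affine in $\alpha$. Using (2.3), we get
$$\mathcal D^{\eta_*}(a,b)\ge\frac{\alpha-\alpha_0}2\big(D\eta_*(b)-D\eta_*(a)\big)(b-a)\ge c\max(\rho_a,\rho_b)^{\beta-2}|b-a|^2. \tag{6.5}$$
Since $|b-a|\le C\max(\rho_a,\rho_b)$, the right side is at least $c|b-a|^\beta$.

On the convex hull of $u_h(I_j)$ we have $\rho\ge\sigma_j$. So (2.3) and (3.2) give $B_j^{\eta_*}\ge c\,\sigma_j^{\beta-2}h_jo_j^2$, and therefore
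$$\kappa_jB_j^{\eta_*}\ge cK\sigma_j^{-2}o_j^2\big(\|r\|_j+o_j^{p+1}\big). \tag{6.6}$$
Since $\sigma_j\le C$, the lower bound on $G_j$ follows.

The function $(\partial_xu_h)^{\mathsf T}D^2\eta^\psi(\bar u_j)$ is a polynomial of degree at most $p-1$, so it is orthogonal to $r$. By (2.3), (3.2) and (6.6),
$$|V_j^{\eta^\psi}|=\Big|\int_{I_j}(\partial_xu_h)^{\mathsf T}\big(D^2\eta^\psi(u_h)-D^2\eta^\psi(\bar u_j)\big)r\,dx\Big|\le C_\psi\sigma_j^{-2}o_j^2\|r\|_j\le\frac{C_\psi}KG_j .$$

Finally, $\mathcal D_j^\eta$ and $B_j^\eta$ are linear in the entropy pair and nonnegative for convex weak entropies. By Theorem 2.4, both $\eta^\psi-(\min\psi'')\eta_*$ and $(\max\psi'')\eta_*-\eta^\psi$ are convex. Hence $V_j^{\eta^\psi}-\Pi_j^{\eta^\psi}$ lies between $(\min\psi'')G_j$ and $(\max\psi'')G_j$. This proves (6.4). ∎

**Theorem 6.3 (unconditional convergence for gas dynamics).** Let $\gamma>1$ and $p\ge1$, and let $u_0$ be any measurable function with values in $\mathfrak O$. There is $K_0=K_0(\gamma,M,p)$ such that the following holds for $K\ge K_0$. For any sequence of meshes with $h\to0$, a subsequence of the solutions of (3.1), (6.1) converges almost everywhere in $S^1\times(0,\infty)$ to an entropy solution $u$ with values in $\mathfrak O$.

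If in addition $K\to\infty$ as $h\to0$, then $\langle u,\eta^\psi,\varphi\rangle\ge0$ for every convex $\psi$ and every test function $\varphi\ge0$.

*Proof.* Choose $K_0\ge1$ so that (6.4) gives $\Pi_j^{\eta_*}\le-\frac12G_j$. Summing (4.4) over the cells and integrating in time, we obtain
$$\int_0^\infty\sum_jG_j\,dt\le2\int_{S^1}\eta_*(u_h(\cdot,0))\,dx\le C .$$
By Lemma 6.2, $J_j^\beta+o_j^{p+3}=O(h)$ in $L^1$, and $\Pi_h^{\eta^\psi}$ is bounded in $L^1$ for every $\psi$.

By Lemma 6.1, $u_h$ takes values in $\mathfrak O$. There $F$ is Lipschitz, and $D\eta^\psi$ is bounded by (2.3). So Lemma 4.4 and Theorem 2.4 give a subsequence converging almost everywhere. Since $\Pi_h^{\eta_*}\le0$, the second part of Lemma 4.4 shows that the limit is an entropy solution.

If $K\to\infty$ and $\min\psi''>0$, then (6.4) gives $\Pi_h^{\eta^\psi}\le0$ for small $h$, and Lemma 4.4 gives the inequality for $\eta^\psi$. For general convex $\psi$, apply this to $\psi(s)+\varepsilon s^2$ and let $\varepsilon\to0$. ∎

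The damping does not reduce the usual order of accuracy [ZS06] on smooth solutions, even when $K$ grows. For example, $K=K_0+|\log h|$ is allowed in both Theorem 6.3 and the next result.

**Proposition 6.4 (high order accuracy).** Let $u$ be a smooth solution on $S^1\times[0,T]$ with values in the interior of $\mathfrak O$. Assume that the meshes are quasi-uniform, that $K\le h^{-1/4}$, and that $u_h(\cdot,0)$ is the $L^2$ projection of $u_0$. Then, for small $h$,
$$\max_{0\le t\le T}\|u_h(\cdot,t)-u(\cdot,t)\|_{L^2(S^1)}\le Ch^{p+1/2}.$$

*Proof.* Put
$$e:=u_h-u,\qquad e_j:=\|e\|_j+h^{p+1},\qquad\epsilon_j:=h^{1/2}e_j+h^{p+1}.$$
On $I_j$ the function $e$ is within $Ch^{p+1}$ of a polynomial, so
$$\sum_jh\,e_j^2\le C\big(\|e\|_{L^2}^2+h^{2p+2}\big). \tag{6.7}$$
We work on the maximal time interval on which $e_j\le h^{3/4}$ for all $j$. There $\sigma_j\ge c$, $o_j\le Ch^{3/4}$ and $o_j^{p+1}\le C\epsilon_j$.

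Let $g$ be smooth near the range of $u$. Let $\tilde u\in\mathbb P^p$ be the Taylor polynomial of $u$ at the midpoint of $I_j$, and put $\tilde e=u_h-\tilde u$. Then
$$g(u_h)=g(\tilde u)+\Big(\int_0^1Dg(\tilde u+s\tilde e)\,ds\Big)\tilde e .$$
In the norm $\|\cdot\|_j+h_j\|\partial_x\cdot\|_j$, the bracket is within $Ch^{3/4}$ of a constant, and $\tilde e$ has size at most $Ce_j$. So in this norm both $g(u_h)$ and $g(u)$ are within $C\epsilon_j$ of $\mathbb P^p$. In particular, (4.2) gives $\|r\|_j\le C(\epsilon_j+J_j)$.

Consider the relative entropy
$$H:=\int_{S^1}\eta_*(u_h)-\eta_*(u)-D\eta_*(u)\,e\,dx,$$
which is comparable to $\|e\|_{L^2}^2$. From (4.1), (4.4) and the symmetry of $D^2\eta_*Df$ we obtain
$$\begin{aligned}\frac{dH}{dt}+\sum_j\mathcal D_j^{\eta_*}={}&-\int_{S^1}\partial_x\big(D\eta_*(u)\big)\big(f(u_h)-f(u)-Df(u)e\big)\,dx\\&+\sum_j\int_{I_j}\partial_x\big(D\eta_*(u_h)-D\eta_*(u)\big)\,r\,dx\\&-\sum_j\kappa_j\int_{I_j}\big(D\eta_*(u_h)-D\eta_*(u)\big)(u_h-\bar u_j)\,dx .\end{aligned}$$
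The first term on the right is at most $CH$. By the orthogonality of $r$, each summand in the second is at most $C\epsilon_j(\epsilon_j+J_j)$. Each summand in the third is at most
$$C\kappa_jh_jo_je_j\le CK(\epsilon_j+J_j)h^{3/4}e_j\le C\epsilon_j(\epsilon_j+J_j).$$
By (6.5), $\sum_j\mathcal D_j^{\eta_*}\ge c\sum_jJ_j^2$. Young's inequality and (6.7) then give
$$\frac{dH}{dt}\le CH+C\sum_j\epsilon_j^2\le CH+Ch^{2p+1}.$$
Gronwall's inequality yields $\|e\|_{L^2}\le Ch^{p+1/2}$. By (6.7), $e_j\le Ch^p<h^{3/4}$ for small $h$. So the maximal interval is all of $[0,T]$. ∎
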